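# A power-saving remainder in the Weyl law for the volume spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Weyl law for the $p$-widths of mod 2 $k$-cycles with a power-saving remainder, on every compact Riemannian $n$-manifold and for all $1\le k<n$. For hypersurfaces in flat tori and parallelepipeds the remainder is bounded. The proof rests on a gluing theorem with purely additive error, and on a construction that turns a $p$-sweepout of a box into almost a $2p$-sweepout of the doubled box.

## 1. Introduction

Throughout, $1\le k<n$ and $m=n-k$. Chains and cohomology have $\mathbb Z_2$ coefficients.

Let $M$ be a compact connected Riemannian $n$-manifold. Let $\mathcal Z_k(M)$ be the space of $k$-cycles relative to $\partial M$, with the flat topology, and let $\lambda\in H^m(\mathcal Z_k(M))$ be its fundamental class. A *$p$-sweepout* is a continuous map $F:X\to\mathcal Z_k(M)$ from a finite complex such that $(F^*\lambda)^p\ne0$ and $F$ has no concentration of mass, that is, $\sup_{x,y}\|F(x)\|(B(y,r))\to0$ as $r\to0$. The *$p$-width* is
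$$\omega_p(M)=\omega_p^k(M)=\inf_F\sup_{x\in X}\mathbf M(F(x)).$$

### Known results

Gromov [Gr] conjectured that
$$\omega_p^k(M)=a_{n,k}\operatorname{Vol}(M)^{k/n}p^{(n-k)/n}\,(1+o(1)).\tag{1.1}$$
The order of growth is due to Gromov and Guth [Gu]. Liokumovich, Marques and Neves [LMN] proved (1.1) for $k=n-1$, and for all $k$ on Euclidean domains with the relative homology of a ball. Guth and Liokumovich [GL] proved it for $(n,k)=(3,1)$, and Staffa [St] for $k=1$ and all $n$. Recently Wu [Wu] proved it for all $n$ and $k$.

These theorems give no rate of convergence. Remainder terms are known for certain surfaces whose widths have been computed exactly, such as the round sphere [CM], the hemisphere [MK] and flat 2-tori [Su]. To my knowledge, no rate was known for a general surface, or for any manifold of dimension at least 3, even for hypersurfaces in a cube.

### New results

**Theorem 1.1.** *Let $M$ be a compact connected smooth Riemannian $n$-manifold with smooth, possibly empty, boundary, and let $1\le k<n$. Then, as $p\to\infty$,*
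$$\omega_p^k(M)=a_{n,k}\operatorname{Vol}(M)^{k/n}p^{(n-k)/n}\left(1+O\Big(\big(p^{-1/n}\log p\big)^{\frac{2k}{2n+k-2}}\Big)\right).$$

For 1-cycles, this replaces the $o(1)$ in Staffa's theorem by $O((p^{-1/n}\log p)^{2/(2n-1)})$. For hypersurfaces, the main term has order $p^{1/n}$ and the remainder is $O(p^{1/(3n)}(\log p)^{2/3})$. Flat metrics give better bounds.

**Theorem 1.2.** (a) *Let $M$ be a closed connected flat manifold, a smooth compact connected domain in $\mathbb R^n$, or a convex polytope. Put $\gamma=\frac{k}{n-1}\max(1,n-k-1)$. Then*
$$\omega_p^k(M)=a_{n,k}\operatorname{Vol}(M)^{k/n}p^{(n-k)/n}+O\big(p^{\frac{n-k-1}{n-1}}(\log p)^\gamma\big).$$
(b) *If $M$ is a flat torus or a parallelepiped, then*
$$\omega_p^{n-1}(M)=a_{n,n-1}\operatorname{Vol}(M)^{(n-1)/n}p^{1/n}+O(1).$$

I do not claim that the exponents are optimal.

### Method

There are two obstacles to a rate.

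First, $a_{n,k}$ is obtained in [LMN] from a superadditivity argument, which does not control the speed of convergence even for a box. Section 6 proves an almost matching inequality in the opposite direction.

Second, cutting and gluing sweepouts must have a cost that is controlled uniformly in the number of parameters and of pieces. Sections 3–5 provide such a bound.

The cut-and-paste strategy comes from [LMN]. Localizing a family by changing it in one ball at a time is as in [Al, GL, St]. Mod 2 cancellation in a grid is used as in [Gu]. Gluing first without a mass bound and removing the excess mass afterwards is the plan followed in [Wu]. Our way of removing the mass is different: we use Birkhoff-type local minimization, which loses no multiplicative factor.

The only results on widths that we use are the following, for a rectangular box $\Omega$ of volume 1 and integers $\ell\ge1$:
$$\lim_{p\to\infty}p^{-m/n}\omega_p(\Omega)=a_{n,k}\in(0,\infty),\qquad \omega_{\ell^np}(\Omega)\ge\ell^{m}\omega_p(\Omega).\tag{1.2}$$
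The first is [LMN, Theorem 1.3]. The second is the Lusternik–Schnirelmann inequality [LMN, §1.4 and §3] for the subdivision of $\Omega$ into $\ell^n$ similar boxes.

## 2. Chains and discrete families

### 2.1 Conventions

A *domain* is a manifold as in Theorem 1.1, or a convex $n$-polytope. For each domain $M$ we fix a closed connected Riemannian $n$-manifold $N\supset M$, and we measure distances in $N$. If $M\subset\mathbb R^n$, we take $N$ to be a large flat torus.

Constants $C,c,h_0,r_0$ depend only on $k$ and on the domains in question. They never depend on $p$ or on the parameter space.

We write $E^r$ for the closed $r$-neighbourhood of $E$, and $\operatorname{cov}(E,r)$ for the least number of open $r$-balls covering $E$. We use freely that $\operatorname{cov}(E^{Kr},r)\le C_K\operatorname{cov}(E,Kr)$ for $K\ge1$.

Let $\mathcal C_j(M)=\mathbf I_j(M)/\mathbf I_j(\partial M)$ be the group of relative integral mod 2 chains. Mass and support refer to the part of a chain in the interior of $M$, and $\mathcal F$ is the flat norm. We use these standard facts ([Fl], [Fe, §4.2, §4.4], [LMN, §2]).

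* **Homology.** The homology of $\mathcal C_*(M)$ is $H_*(M,\partial M)$. The only $n$-cycles are $0$ and $[M]$.
* **Isoperimetry.** A cycle $T$ with $\mathcal F(T)$ small bounds a chain of mass at most $C\mathcal F(T)$.
* **Slicing.** If $u$ is 1-Lipschitz, then $\partial(T\llcorner\{u<r\})=(\partial T)\llcorner\{u<r\}+\langle T,u,r\rangle$ for almost every $r$, and $\mathbf M\langle T,u,r\rangle\le\frac{d}{dr}\|T\|\{u<r\}$.
* **Compactness.** The cycles of mass at most a given constant form a flat-compact set. Mass on open sets is lower semicontinuous.
* **Deformation.** For a $k$-chain $T$ in a Euclidean space and $\eta>0$, we can write $T=P+Q+\partial R$. Here $P$ is a sum of distinct $k$-faces of a grid of mesh $\eta$, $\mathbf M(Q)\le C\eta\,\mathbf M(\partial T)$, and all supports lie within $C\eta$ of $\operatorname{spt}T$.

Restriction to a compact Lipschitz subdomain $M_1\subset M$ is a chain map $\mathcal C_*(M)\to\mathcal C_*(M_1)$. It does not increase mass and sends $[M]$ to $[M_1]$. To get an integral representative of the restriction, add to $T\llcorner M_1$ the projection to $\partial M_1$ of its part in a generic collar, as in [LMN, §2.3].

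### 2.2 Discrete families

A *parameter space* is a set $X\subset\mathbb R^D$ homeomorphic to a finite simplicial complex. Such a space is also homeomorphic to a cubical complex, so these spaces define the usual widths.

Let $A^j(X)$ be the Alexander–Spanier cochains, with coboundary $\delta$. They compute $H^*(X)$ [Sp, Ch. 6]. An element $c\in A^j(X)\otimes\mathcal C_i(M)$ is a function $X^{j+1}\to\mathcal C_i(M)$ with finitely many values, taken modulo functions that vanish near the diagonal. No continuity is required, and
$$(\delta c)(x_0,\dots,x_{j+1})=\sum_l c(x_0,\dots,\widehat{x_l},\dots,x_{j+1}).$$
Put $\mathbf d=\delta+\partial$.

A *discrete family* in $M$ over $X$ is a sum $\phi=\phi_0+\dots+\phi_m$, with $\phi_j\in A^j(X)\otimes\mathcal C_{k+j}(M)$, such that $\mathbf d\phi=0$. Setting $\phi_{m+1}=0$, this means
$$\partial\phi_0=0,\qquad \partial\phi_{j+1}=\delta\phi_j\quad(0\le j\le m).$$

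By the Künneth formula, the homology class of $\phi$ lies in $\bigoplus_jH^j(X)\otimes H_{k+j}(M,\partial M)$. Let $[\phi]\in H^m(X)$ be the coefficient of $[M]$. It is unchanged by adding $\mathbf d\psi$ and by restricting to a subdomain.

If $M$ is a convex polytope, there are no other components. So for any cocycle $\bar\alpha$ representing $[\phi]$ there is a $\psi$ with
$$\phi=\bar\alpha\otimes[M]+\mathbf d\psi.\tag{2.1}$$

Evaluating $\phi$ on the simplices of a fine triangulation gives a chain map of the kind used to define $\lambda$ ([Al], [Gu], [LMN, §2.5]). In our notation that definition reads as follows.

**(A)** *There is $\varepsilon_M>0$ with this property. Suppose $F:X\to\mathcal Z_k(M)$ is continuous, $\mathcal F(\phi_0(x)+F(x))\le\varepsilon_M$ for all $x$, and $\mathbf M(\phi_j)\le\varepsilon_M$ near the diagonal for all $j\ge1$. Then $F^*\lambda=[\phi]$.*

The *support* of a cochain $c$ is the compact set $|c|\subset X\times M$ defined as follows. A point $(x,y)$ is outside $|c|$ if it has a neighbourhood $U\times V$ such that $c(x_0,\dots,x_j)$ vanishes on $V$ whenever all $x_l\in U$. Neither $\delta$ nor $\partial$ enlarges supports.

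The *defect set* of a discrete family is
$$S(\phi)=\bigcup_{j\ge1}|\phi_j|.$$
Away from it, $\phi_0(x)$ is locally independent of $x$.

Write $S_x$ for the fibre of $S\subset X\times M$ over $x$. The following facts are immediate from compactness.

* **(K1)** If $O\supset|c|_x$ is open, then $\operatorname{spt}c(x_0,\dots,x_j)\subset O$ for all tuples near $x$.
* **(K2)** Given $\eta>0$, all tuples of sufficiently small diameter satisfy $\{x_0,\dots,x_j\}\times\operatorname{spt}c(x_0,\dots,x_j)\subset|c|^\eta$.
* **(K3)** Let $S$ be compact, and let $O_x\supset S_x$ be open for each $x$. For small $\eta$, every fibre of $S^\eta$ lies in one of the sets $O_x$.

## 3. Localization

**Lemma 3.1.** *Let $\phi$ be a discrete family in a domain $M$ over $X\subset\mathbb R^D$, and let $\rho,\eta>0$. There is a discrete family $\phi'$ with $[\phi']=[\phi]$ such that, for every $x$,*
$$\operatorname{cov}(S(\phi')_x,\rho)\le mD,\qquad \operatorname{spt}(\phi'_0(x)+\phi_0(x))\subset(S(\phi)^\eta)_x.$$

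*Proof.* Cover $M$ by balls $B(y_a,\rho/3)$, $1\le a\le J$. We work through the levels $j=m,m-1,\dots,1$. At each level we perform the following step for $a=1,\dots,J$, always calling the current family $\phi$.

Fix functions representing the cochains $\phi_i$. Choose a grid of half-open cubes in $\mathbb R^D$, of very small mesh, that shares no hyperplane with the grids used before. Let $W_a$ be the union of its hyperplanes. For each cube $G$ meeting $X$, choose a point $x_G\in G\cap X$ and a ball $B_G=B(y_a,r_G)$. Here $r_G\in(\rho/3,2\rho/3)$ is a radius at which all values of $\phi_j$ can be sliced. Define
$$\psi(x_1,\dots,x_j)=\phi_j(x_G,x_1,\dots,x_j)\llcorner B_G,\qquad\text{where }x_1\in G.$$
Replace $\phi$ by $\phi+\mathbf d\psi$. This adds $\delta\psi$ to $\phi_j$ and $\partial\psi$ to $\phi_{j-1}$.

Given $\eta'>0$, (K2) gives $|\psi|\subset|\phi_j|^{\eta'}$ if the mesh is small. There are $mJ$ steps, so taking $\eta'\le\eta/(mJ)$ proves the second assertion.

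If $x_0,\dots,x_j$ lie in one cube $G$, the identity $\delta\phi_j=\partial\phi_{j+1}$ gives
$$(\phi_j+\delta\psi)(x_0,\dots,x_j)=\phi_j(x_0,\dots,x_j)\llcorner(M\setminus B_G)+\big(\partial\phi_{j+1}(x_G,x_0,\dots,x_j)\big)\llcorner B_G.$$
For arbitrary tuples, $\delta\psi$ is supported in $\bar B(y_a,2\rho/3)$. By (K2), for small mesh,
$$|\phi_j+\delta\psi|\subset\big(|\phi_j|\setminus(X\times B(y_a,\rho/3))\big)\ \cup\ |\phi_{j+1}|^{\eta'}\ \cup\ \big(W_a\times\bar B(y_a,2\rho/3)\big).$$
Hence at the end of level $j$,
$$|\phi_j|\subset|\phi_{j+1}|^{\eta'}\cup\bigcup_aW_a\times\bar B(y_a,2\rho/3).$$
The components $\phi_j,\dots,\phi_m$ are not changed afterwards.

Each coordinate of a point $x$ lies on a hyperplane of at most one grid, so $x$ belongs to at most $D$ of the sets $W_a$. At each level choose $\eta'$ small, using (K3). By descending induction on $j$, the fibres of $\bigcup_{i\ge j}|\phi_i|$ are covered by $(m-j+1)D$ open $\rho$-balls. ∎

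The same steps discretize a continuous family. This is a variant of the approximation theorems of [GL, St].

**Lemma 3.2.** *Let $X\subset\mathbb R^D$, and let $F:X\to\mathcal Z_k(M)$ be continuous with $\mathbf M(F)\le t$. For all $\rho,\varepsilon>0$ there is a discrete family $\phi$ such that, for every $x$,*
$$[\phi]=F^*\lambda,\qquad\mathbf M(\phi_0(x))\le t+\varepsilon,\qquad\operatorname{cov}(S(\phi)_x,\rho)\le mD.$$

*Proof.* Call $\phi$ *$(K,e)$-fine* if every point of $X$ has a neighbourhood $U$ with two properties. On tuples from $U$, each $\phi_j$ takes at most $K$ values. For $j\ge1$, these values have mass at most $e$.

Take a fine grid, choose points $x_G\in G\cap X$, and put $\phi_0(x)=F(x_G)$ for $x\in G$. Fix an isoperimetric filling of each small cycle. For $j=1,\dots,m$, define $\phi_j$ near the diagonal as the filling of $\delta\phi_{j-1}$. Then $\delta\phi_m=0$, since its values are $n$-cycles of small mass.

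This family is $(K_0,e_0)$-fine, where $K_0$ depends only on $D$ and $m$, and $e_0$ is as small as we like. By (A), its class is $F^*\lambda$.

Now run the steps of Lemma 3.1 with the following choices. Suppose the current family is $(K,e)$-fine. Take the mesh so small that each set $3G\cap X$ lies in one of the neighbourhoods $U$. By slicing, choose $r_G$ so that the at most $K$ values of $\phi_j$ on tuples from $3G\cap X$ all have slices of mass at most $3Ke/\rho$.

Near the diagonal we then have $\mathbf M(\psi)\le e$ and
$$\partial\psi(x_1,\dots,x_j)=(\delta\phi_{j-1})(x_G,x_1,\dots,x_j)\llcorner B_G+(\text{slice}).$$
For $j\ge2$, this has mass at most $(j+1)e+3Ke/\rho$. For $j=1$, the new $\phi_0(x)$ is
$$\phi_0(x)\llcorner(M\setminus B_G)+\phi_0(x_G)\llcorner B_G+(\text{slice}).$$
In that case choose $x_G$, after $r_G$, to minimize $\|\phi_0(\cdot)\|(B_G)$ on $G\cap X$. Then $\mathbf M(\phi_0(x))$ increases by at most $3Ke/\rho$.

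In both cases the new family is $(K',K'e)$-fine, with $K'$ depending only on $K,D,m,\rho$. The number of steps does not depend on $e_0$. So the total increase of mass tends to $0$ with $e_0$. ∎

## 4. From discrete families to sweepouts

The next two lemmas concern single cycles in the closed manifold $N$.

**Lemma 4.1.** *Let $T$ be a $k$-cycle in $N$, let $E\subset N$ be compact, and let $h\le h_0$. There is a $k$-cycle $T'$ with*
$$\operatorname{spt}(T+T')\subset E^h,\qquad\mathbf M(T')\le\|T\|(N\setminus E)+C\operatorname{cov}(E,h)\,h^k.$$

*Proof.* We may assume $L=\operatorname{cov}(E,h)\ge1$. Put $\mu(r)=\|T\|(E^r\setminus E)$. For almost every $r\in(0,h/2)$, the chain $T_r=T\llcorner E^r$ has $\mathbf M(\partial T_r)\le\mu'(r)$.

Embed $N$ in a Euclidean space, and apply the deformation theorem to $T_r$ with mesh $\eta\le ch$. The set $E^r$ is covered by $CL(h/\eta)^n$ balls of radius $\eta$, and each face occurs in $P$ at most once. Hence $\mathbf M(P)\le CL(h/\eta)^n\eta^k$.

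Replace $T_r$ by the nearest-point projection of $P+Q$ to $N$. If $c$ is small, this gives a cycle $T'$ with $\operatorname{spt}(T+T')\subset E^h$ and
$$\mathbf M(T')\le\|T\|(N\setminus E)-\mu(r)+C_0Lh^k(h/\eta)^m+C_0\eta\,\mu'(r).$$

Suppose that none of these cycles satisfies the lemma with constant $K$. Then $f=K+\mu/(Lh^k)$ satisfies
$$f(r)\le C_0(h/\eta)^m+C_0\eta f'(r)$$
for almost every $r$ and all $\eta\le ch$. If $K$ is large, we may take $\eta=h(2C_0/f(r))^{1/m}$. This gives $f'f^{-1-1/m}\ge c_1/h$, with $c_1>0$ independent of $K$.

Since $f$ is nondecreasing and $f\ge K$, integration over $(0,h/2)$ gives $mK^{-1/m}\ge c_1/2$. This is false for large $K$. ∎

**Lemma 4.2.** *For $\rho\le h_0$ there is a map $\mathcal H_\rho:\mathcal Z_k(N)\to\mathcal C_{k+1}(N)$, not required to be linear or continuous, such that $\mathcal R_\rho T=T+\partial\mathcal H_\rho T$ has the following properties.*

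* **(R1)** *$\mathcal H_\rho T+\mathcal H_\rho T'$ and $\mathcal R_\rho T+\mathcal R_\rho T'$ are supported in $(\operatorname{spt}(T+T'))^{C\rho}$.*
* **(R2)** *$\|\mathcal R_\rho T\|(U)\le\|T\|(U^{C\rho})$ for every Borel set $U$.*
* **(R3)** *$\mathbf M(\mathcal H_\rho T)\le C\rho\,\mathbf M(T)$.*
* **(R4)** *$\|\mathcal R_\rho T\|(U)\le C\rho^k\operatorname{cov}(U,\rho)$ for every Borel set $U$.*

*Proof.* Take a maximal $\rho$-separated set $\{y_a\}$ and put $K_a=\bar B(y_a,2\rho)$. Colour the indices with a bounded number $\kappa$ of colours, so that centres of the same colour are more than $10\rho$ apart.

Given $T$, choose a cycle $Z_a$ that minimizes $\mathbf M(T\llcorner K_a+Z)$ among all cycles $Z$ supported in $K_a$. It exists by compactness. Make the choice depend only on $T\llcorner K_a$. Since $\mathbf M(Z_a)\le2\|T\|(K_a)$, the cone over $Z_a$ from $y_a$ has mass at most $C\rho\|T\|(K_a)$.

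Put $T_0=T$. For $i=1,\dots,\kappa$, obtain $T_i$ from $T_{i-1}$ by adding the cycles $Z_a$ chosen for $T_{i-1}$, for all $a$ of colour $i$. Let $\mathcal H_\rho T$ be the sum of all the cones, so that $\mathcal R_\rho T=T_\kappa$. Properties (R1)–(R3) hold for each colour, hence for the composition.

For (R4), let $K$ be the union of the balls $K_a$ of colour $i$. We claim that for all $y$ and all $r\le\rho/2$,
$$\|T_i\|(\bar B(y,r))\le2\|T_{i-1}\|(\bar B(y,2r)\setminus K)+Cr^k.\tag{4.1}$$
Write $E=\bar B(y,r)$ and $B=\bar B(y,2r)$. If $B$ misses $K$, the claim is clear. Otherwise $B$ meets exactly one ball $K_a$ of colour $i$.

Lemma 4.1 gives a cycle $Z$ supported in $B$ with
$$\mathbf M(T_i\llcorner B+Z)\le\|T_i\|(B\setminus E)+Cr^k.$$
For small $h_0$, the radial retraction $\pi:B(y_a,5\rho)\to K_a$ does not increase lengths. We have
$$T_i\llcorner K_a+\pi_\#Z=T_i\llcorner(K_a\setminus B)+\pi_\#(T_i\llcorner B+Z)+\pi_\#(T_i\llcorner(B\setminus K_a)).$$
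By minimality, the left side has mass at least $\|T_i\|(K_a)$. Hence
$$\|T_i\|(B\cap K_a)\le\|T_i\|(B\setminus E)+\|T_i\|(B\setminus K_a)+Cr^k.$$
Add $\|T_i\|(B\setminus K_a)$ to both sides. Since $T_i=T_{i-1}$ on $B\setminus K_a$, this proves (4.1).

Now fix $y$, and choose $a$ with $d(y,y_a)\le\rho$, so that $\bar B(y,\rho)\subset K_a$. Start with $i=\kappa$ and $r=2^{-\kappa}\rho$. Apply (4.1) repeatedly, lowering $i$ by one and doubling $r$ each time. When $i$ reaches the colour of $a$, the first term on the right vanishes. Thus $\|T_\kappa\|(\bar B(y,2^{-\kappa}\rho))\le C\rho^k$, which gives (R4). ∎

**Theorem 4.3 (realization).** *Let $M\subset N$ be a domain, let $\phi$ be a discrete family in $N$ over $X\subset\mathbb R^D$, and let $h\le h_0$. Suppose that for each $x$ there is a compact set $E_x$ with*
$$\partial M\cup(S(\phi)_x\cap M)\subset E_x,\qquad\operatorname{cov}(E_x,h)\le L,\qquad\|\phi_0(x)\|(N\setminus E_x)\le t.$$
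*Then there is a continuous map $F:X\to\mathcal Z_k(M)$ without concentration of mass such that $F^*\lambda=[\phi]$ and*
$$\sup_x\mathbf M(F(x))\le t+C(L+D)h^k.$$

No bound is assumed on the mass in $E_x$, or on $\phi_1,\dots,\phi_m$.

*Proof.* **The iteration.** Put $\rho_i=2^{-i}h$ and $\phi^{-1}=\phi$. For $i\ge0$, apply Lemma 3.1 in $N$ to $\phi^{i-1}$, with $\rho=\rho_i$ and sufficiently small $\eta$. Call the result $\tilde\phi^i$, and set
$$\phi^i=\tilde\phi^i+\mathbf d(\mathcal H_{\rho_i}\circ\tilde\phi^i_0).$$
Then $[\phi^i]=[\phi]$ and $\phi^i_0=\mathcal R_{\rho_i}\circ\tilde\phi^i_0$.

Since $\delta\tilde\phi^i_0=\partial\tilde\phi^i_1$, properties (K1) and (R1) give $S(\phi^i)_x\subset(S(\tilde\phi^i)_x)^{C\rho_i}$. Hence
$$\operatorname{cov}(S(\phi^i)_x,\rho_i)\le CD.\tag{4.2}$$
By Lemma 3.1 and (K3), the support of $\tilde\phi^{i+1}_0(x)+\phi^i_0(x)$ is covered by $CD$ balls of radius $\rho_i$. Apply $\mathcal R_{\rho_{i+1}}$ to both cycles. By (R1) and (R4),
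$$\mathbf M\big(\phi^{i+1}_0(x)+\mathcal R_{\rho_{i+1}}\phi^i_0(x)\big)\le CD\rho_i^k.\tag{4.3}$$
Combining this with (R2) and summing geometric series gives, for every Borel set $U$,
$$\|\phi^l_0(x)\|(U)\le\|\phi^i_0(x)\|(U^{C_1\rho_i})+CD\rho_i^k\qquad(l\ge i\ge0).\tag{4.4}$$

**The limit.** By (4.4), the masses of the $\phi_0^l(x)$ are bounded. By (4.3) and (R3), $\phi^i_0$ converges uniformly in the flat norm to a map $\hat F:X\to\mathcal Z_k(N)$.

By (4.2), (K1) and (R4), we have
$$\mathbf M(\delta\phi^i_0)\le CD\rho_i^k\quad\text{near the diagonal}.\tag{4.5}$$
Hence $\hat F$ is continuous. By (4.4), (R4) and lower semicontinuity, $\|\hat F(x)\|(B(y,\rho_i))\le CD\rho_i^k$. So there is no concentration of mass. Let $F$ be the restriction of $\hat F$ to $M$.

**The mass bound.** Fix $x$. Lemma 4.1 gives a cycle $T$ with
$$\mathbf M(T)\le t+CLh^k,\qquad\operatorname{spt}(T+\phi_0(x))\subset E_x^h.$$
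By (K3), with $\eta$ small in the first step, $\tilde\phi^0_0(x)+\phi_0(x)$ is supported in $(S(\phi)_{x'})^h$ for some $x'$.

Put $E=E_x\cup E_{x'}$, and recall that $\partial M\subset E$. By (R1), the cycles $\phi^0_0(x)$ and $\mathcal R_hT$ agree on $M\setminus E^{Ch}$. Also $M^{C_1h}\setminus M\subset E^{C_1h}$. By (R2) and (R4),
$$\|\phi^0_0(x)\|(M^{C_1h})\le\mathbf M(\mathcal R_hT)+\|\phi^0_0(x)\|(E^{Ch})\le t+CLh^k.$$
Now (4.4) with $i=0$ and $U=\operatorname{int}M$ gives the stated bound.

**The class.** Call a chain *$\varepsilon$-thin* if its support is covered by finitely many closed balls whose radii sum to at most $\varepsilon$. By merging balls, we may take them disjoint. For small $\varepsilon$, coning in each ball writes an $\varepsilon$-thin chain $T$ of dimension at least 2 as
$$T=\partial c(T)+T',\qquad c(T)\ \ \varepsilon\text{-thin},\qquad\mathbf M(T')\le C\varepsilon\,\mathbf M(\partial T).$$

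By (4.2) and (K1), the values of $\phi^i_1,\dots,\phi^i_m$ near the diagonal are $CD\rho_i$-thin. Take $i$ large. For $j=1,\dots,m-1$ in turn, add $\mathbf d(c\circ\phi^i_j)$ to $\phi^i$. After this step, $\mathbf M(\phi^i_j)\le\mathbf M(\delta\phi^i_{j-1})$ near the diagonal, and $\phi^i_{j+1}$ is still $CD\rho_i$-thin, with a larger $C$.

A thin $n$-chain automatically has small mass. So by (4.5), all higher components now have mass tending to $0$ as $i\to\infty$. Neither $\phi^i_0$ nor $[\phi^i]$ has changed. Restricting to $M$ and applying (A) gives $F^*\lambda=[\phi]$. ∎

## 5. Cutting and pasting

**Proposition 5.1.** *Let $M,M'$ be domains, and let $P_1,\dots,P_J$ be convex $n$-polytopes. Let $f_i:P_i\to M$ and $f'_i:P_i\to M'$ be two families of smooth embeddings, each having images with disjoint interiors. Suppose that $\|d(f'_i\circ f_i^{-1})\|\le\Lambda$, and put $E=M'\setminus\bigcup_if'_i(\operatorname{int}P_i)$. Then for $h\le h_0$,*
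$$\omega_p(M')\le\Lambda^k\omega_p(M)+C\big(p+\operatorname{cov}(E,h)\big)h^k,$$
*where $C$ and $h_0$ depend only on $M'$ and $k$.*

*Proof.* Take a $p$-sweepout $F:X\to\mathcal Z_k(M)$ of mass at most $\omega_p(M)+\varepsilon$. Passing to the $mp$-skeleton, we may assume $X\subset\mathbb R^D$ with $D=2mp+1$. Let $\bar\alpha$ be a cocycle representing $F^*\lambda$.

Let $P_i(\tau)$ be $P_i$ shrunk by the factor $1-\tau$ about an interior point. Fix $\tau_0>0$ so small that $M'\setminus\bigcup f'_i(\operatorname{int}P_i(2\tau_0))\subset E^h$. Choose $\rho$ so small that each $\rho$-ball meets at most one set $f_i(P_i(\tau_0))$, and that $f'_if_i^{-1}$ maps the intersection into an $h$-ball. Let $\phi$ be given by Lemma 3.2 for these $\rho$ and $\varepsilon$.

Restrict $\phi$ to $f_i(P_i)$ and pull it back to $P_i$. By (2.1), the result equals $\bar\alpha\otimes[P_i]+\mathbf d\psi^i$ for some $\psi^i$. Choose $\tau\in(\tau_0,2\tau_0)$ so that the finitely many values of all the $\psi^i\llcorner P_i(\tau)$ are integral chains. In the closed manifold $N'\supset M'$ define
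$$\Phi=\bar\alpha\otimes[N']+\mathbf d\sum_i(f'_i)_\#\big(\psi^i\llcorner P_i(\tau)\big).$$

This is a discrete family with $[\Phi]=F^*\lambda$, and $\Phi_0(x)$ is supported in $M'$. On the open set $O_i=f'_i(\operatorname{int}P_i(\tau))$, it equals the push-forward of $\phi$ by $f'_if_i^{-1}$. Put
$$E_x=\Big(M'\setminus\bigcup_iO_i\Big)\cup\bigcup_if'_i\big(P_i(\tau)\cap f_i^{-1}(S(\phi)_x)\big).$$
The hypotheses of Theorem 4.3 hold with $L=C\operatorname{cov}(E,h)+mD$ and $t=\Lambda^k(\omega_p(M)+2\varepsilon)$. Apply that theorem and let $\varepsilon\to0$. ∎

## 6. Doubling a sweepout

The idea is to place two members of a sweepout in two adjacent boxes, and to use a few extra parameters to exchange them slab by slab. The exchange almost doubles the cup length. The number of extra parameters will be
$$s=s(p)=2m\,(1+\lfloor\log_2(mp)\rfloor)^{m-1}.$$

### 6.1 A splitting principle

**Lemma 6.1.** *Let $X$ be a finite complex, and let $\alpha\in H^m(X)$ satisfy $\alpha^p\ne0$. There are a closed smooth $mp$-manifold $Z$, a map $z:Z\to X$, classes $u_1,\dots,u_s\in H^1(Z)$, and a homogeneous polynomial $w$ of degree $m$ such that*
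$$z^*\alpha=w(u_1,\dots,u_s),\qquad\langle w(u)^p,[Z]\rangle=1.$$

*Proof.* By Thom [Th], every mod 2 homology class is represented by a closed smooth manifold. So it suffices to find a space $X_1\to X$ on which $\alpha$ is a polynomial in $s$ classes of degree one and $\alpha^p$ is still nonzero. For $m=1$, take $X_1=X$.

Let $m\ge2$, $d=mp$ and $K=K(\mathbb Z_2,m)$. We may assume $X$ is connected. By Serre [Se], $H^*K$ is a polynomial algebra. Its generators are the images of the fundamental class under $Sq^I$, where $I=(i_1,i_2,\dots)$ satisfies $i_j\ge2i_{j+1}$ and $e(I)=\sum_j(i_j-2i_{j+1})<m$.

**Leading monomials.** Put $f_I=Sq^I(v_1\cdots v_m)\in\mathbb Z_2[v_1,\dots,v_m]$, where $\deg v_i=1$. We claim that the lexicographically largest monomial of $f_I$ has nonincreasing exponents, in which $2^j$ occurs $i_j-2i_{j+1}$ times for each $j\ge1$, and $1$ occurs $m-e(I)$ times.

Indeed, on a monomial whose exponents are powers of 2, $Sq^i$ is the sum over all ways of doubling a set of exponents with sum $i$. Write $I=(i_1,I')$ and use induction. The first $e(I)$ exponents of the leading monomial of $f_{I'}$ have sum $2i_2+(i_1-2i_2)=i_1$. Doubling them gives the claimed monomial. Comparing exponents from left to right shows that every other term is smaller.

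Thus the $f_I$ have distinct leading monomials, each of degree one in $v_m$. Let $g_1,\dots,g_\nu$ be the generators of $H^*K$ of degree at most $d$, and let $f_1,\dots,f_\nu$ be the corresponding polynomials. We obtain two facts:

* $\nu\le(1+\lfloor\log_2d\rfloor)^{m-1}$, so $r:=s/m\ge2\nu$;
* every nontrivial $\overline{\mathbb F}_2$-linear combination of the $f_i$ has nonzero derivative in $v_m$.

**A regular sequence.** Let $\mathbb P=(\mathbb{RP}^\infty)^s$. Divide the degree-one generators of $H^*\mathbb P$ into $r$ blocks $v^{(l)}$ of size $m$, and set
$$w=\sum_{l=1}^rv^{(l)}_1\cdots v^{(l)}_m.$$
The map $\mathbb P\to K$ classifying $w$ sends $g_i$ to $w_i=\sum_lf_i(v^{(l)})$. We show that $w_1,\dots,w_\nu$ is a regular sequence. (For $m=2$, compare [Qu].)

Work over $\overline{\mathbb F}_2$, and let $\Sigma\subset\mathbb A^s$ be the set where $dw_1,\dots,dw_\nu$ are linearly dependent. At a point of $\Sigma$ there is a projective point $[c_1:\dots:c_\nu]$ such that every block $v^{(l)}$ is a critical point of $\sum c_if_i$. For fixed $c$, the critical set has dimension at most $m-1$. Hence
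$$\dim\Sigma\le\nu-1+r(m-1)<s-\nu.$$
Outside $\Sigma$, the common zero set of the $w_i$ is smooth of codimension $\nu$. So the whole zero set has codimension $\nu$, and the homogeneous polynomials $w_i$ form a regular sequence.

It follows that $H^*\mathbb P$ is a free module over $\mathcal A=\mathbb Z_2[g_1,\dots,g_\nu]$, with a basis containing $1$.

**The pullback.** Let $X_1$ be the homotopy pullback of $X\xrightarrow{\alpha}K\xleftarrow{w}\mathbb P$. Then $\alpha=w$ on $X_1$. Since $K$ is simply connected, there is an Eilenberg–Moore spectral sequence [Mc, Ch. 7]
$$E_2=\operatorname{Tor}_{H^*K}(H^*X,H^*\mathbb P)\Longrightarrow H^*X_1.$$

By freeness over $\mathcal A$, the $E_2$ term is the homology of the Koszul complex of $H^*X\otimes_{\mathcal A}H^*\mathbb P$ on the remaining generators of $H^*K$. These have degree greater than $d$. So all groups $\operatorname{Tor}_i$ with $i>0$ lie in total degree at least $d$.

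Differentials raise total degree by one, so none hits $\operatorname{Tor}_0$ in degree $d$. That group therefore injects into $H^d(X_1)$. It equals $(H^*X\otimes_{\mathcal A}H^*\mathbb P)^d$, which contains $H^d(X)\otimes1$. Hence $\alpha^p\ne0$ on $X_1$. ∎

### 6.2 The doubled parameter space

The next construction is a variant of Steenrod's quadratic construction.

**Lemma 6.2.** *Let $X$ and $\alpha$ be as in Lemma 6.1, and assume $s<p$. There are a closed manifold $Y$ of dimension $2mp+s$, a double cover $\pi:\hat Y\to Y$ with deck involution $\iota$, maps $q:\hat Y\to X$ and $\xi:\hat Y\to S^s$, and a class $\beta\in H^m(Y)$ such that*
$$\xi\circ\iota=-\xi,\qquad\pi^*\beta=q^*\alpha,\qquad\beta^{2p-2s}\ne0.$$

*Proof.* Let $V=\mathbb Z_2^s$. For any closed manifold $Z$ with classes $u_1,\dots,u_s\in H^1(Z)$, let $\tilde Z\to Z$ be the associated principal $V$-cover. With $V$ acting diagonally, put
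$$\hat Y=S^s\times(\tilde Z\times\tilde Z)/V,\qquad\iota(\xi,[a,b])=(-\xi,[b,a]),\qquad Y=Y(Z)=\hat Y/\iota.$$
The principal $(V\times\mathbb Z_2)$-cover $S^s\times\tilde Z\times\tilde Z\to Y$ defines classes $y_1,\dots,y_s,\theta\in H^1(Y)$. We have $\theta^{s+1}=0$, because $\theta$ is pulled back from $\mathbb{RP}^s$.

We claim that for every homogeneous polynomial $g$ of degree $\dim Z$,
$$\big\langle y_1\cdots y_s\;g(y_1^2+\theta y_1,\dots,y_s^2+\theta y_s),[Y]\big\rangle=\langle g(u),[Z]\rangle.\tag{6.1}$$
By linearity we may take $g$ to be a monomial. We use induction on $\dim Z$.

Suppose $Z$ is finite and $g=1$. The points $[a,b]$ not fixed by the exchange give spheres in $Y$. The cover is trivial over these spheres, so they contribute $0$. The fixed points are $[a,\gamma a]$, one for each point of $Z$ and each $\gamma\in V$. Each gives a copy of $\mathbb{RP}^s$ on which $y_i=\gamma_i\theta$. Only $\gamma=(1,\dots,1)$ contributes. So both sides of (6.1) equal the number of points of $Z$ mod 2.

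For the inductive step, write $g(u)=u_ig_1(u)$. Choose a smooth function $f:\tilde Z\to\mathbb R$ with $f(\gamma a)=(-1)^{\gamma_i}f(a)$ and with $0$ as a regular value. Its zero set covers a hypersurface $Z_1\subset Z$ dual to $u_i$.

The pair $(f(a)+f(b),\,f(a)-f(b))$ is a section of the sum of the line bundles on $Y$ with classes $y_i$ and $y_i+\theta$. It is transverse to zero, and its zero set is $Y(Z_1)$. So $Y(Z_1)$ is dual to $y_i^2+\theta y_i$. Hence (6.1) for $(Z,g)$ follows from (6.1) for $(Z_1,g_1)$.

Now take $Z,z,u,w$ from Lemma 6.1. Set $\beta=w(y)$ and $q(\xi,[a,b])=z([a])$. Then $\pi^*\beta=q^*\alpha$. We have $w(y^2+\theta y)=\beta^2+\theta\zeta$ for some class $\zeta$. By (6.1) with $g=w^p$, the class $(\beta^2+\theta\zeta)^p$ is nonzero. Since $\theta^{s+1}=0$, it is a multiple of $\beta^{2(p-s)}$. ∎

### 6.3 The doubling inequality

Let $\Omega$ be the box of volume 1 with sides proportional to $1,2^{1/n},\dots,2^{(n-1)/n}$. Two translates $e_+(\Omega)$ and $e_-(\Omega)$, adjacent in the direction of the shortest side, form a box $\Omega_2$ congruent to $2^{1/n}\Omega$.

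**Proposition 6.3.** *If $s=s(p)<p$ and $h\le h_0$, then*
$$2^{k/n}\,\omega_{2p-2s}(\Omega)\le2\,\omega_p(\Omega)+C(p+sh^{1-n})h^k.$$

*Proof.* Take a $p$-sweepout $F$ of $\Omega$ of mass at most $\omega_p(\Omega)+\varepsilon$. Apply Lemma 6.2 to $\alpha=F^*\lambda$. Both $Y$ and $\hat Y$ embed in $\mathbb R^D$ with $D\le Cp$.

Apply Lemma 3.2 to $F\circ q$ with $\rho=h$. This gives a discrete family $\phi$ over $\hat Y$. Let $\bar\beta$ be a cocycle representing $\beta$. By (2.1),
$$\phi=\pi^*\bar\beta\otimes[\Omega]+\mathbf d\psi,\qquad\text{and hence}\qquad\iota^*\phi=\pi^*\bar\beta\otimes[\Omega]+\mathbf d\,\iota^*\psi.\tag{6.2}$$

Choose a box $\Omega'\subset\operatorname{int}\Omega$ with $\Omega\setminus\Omega'\subset(\partial\Omega)^h$. Cut it by hyperplanes parallel to a face into consecutive closed slabs $W_1,\dots,W_J$ of width at most $h$. For generic choices, all values of $\psi\llcorner W_l$ are integral chains, and no value of $\psi$ has mass on $\partial W_l$.

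For $x\in\hat Y$, consider the nonzero polynomial $P_x(t)=\sum_{i=0}^s\xi_i(x)t^i$. Let $\sigma_l(x)\in\{+,-\}$ be its sign immediately to the right of $t=l$. Then $\sigma_l(\iota x)=-\sigma_l(x)$. Define
$$\chi_j(x_0,\dots,x_j)=\sum_l(e_{\sigma_l(x_0)})_\#\big(\psi_j(x_0,\dots,x_j)\llcorner W_l\big).$$

The cochain $\chi+\iota^*\chi$ is $\iota$-invariant. A small tuple in $Y$ has exactly two small lifts, and $\iota$ exchanges them. So $\chi+\iota^*\chi=\pi^*\Psi$ for a cochain $\Psi$ on $Y$. In a flat torus $N\supset\Omega_2$, put
$$\Phi=\bar\beta\otimes[N]+\mathbf d\Psi.$$
This is a discrete family over $Y$ with $[\Phi]=\beta$, and $\Phi_0$ is supported in $\Omega_2$.

Fix $x\in\hat Y$. Call $l$ *bad* if $P_x$ has a zero in $[l-1,l+1]$. There are at most $3s$ bad indices. Let $G$ be the union of $\Omega\setminus\operatorname{int}\Omega'$ and the bad slabs. Then $\operatorname{cov}(G,h)\le Csh^{1-n}$.

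Each component $O$ of $\Omega\setminus G$ is formed by consecutive slabs that are not bad. For these slabs, the signs $\sigma_l(x')$ have a common value $\sigma$ for all $x'$ near $x$. By (6.2), for tuples near $x$,
$$\pi^*\Phi=(e_\sigma)_\#\phi\ \text{ on }e_\sigma(O),\qquad\pi^*\Phi=(e_{-\sigma})_\#\iota^*\phi\ \text{ on }e_{-\sigma}(O).$$

Put
$$E_{\pi(x)}=\bigcup_\pm e_\pm\big(G\cup S(\phi)_x\cup S(\phi)_{\iota x}\big).$$
This set contains $\partial\Omega_2$ and $S(\Phi)_{\pi(x)}\cap\Omega_2$. It is covered by $C(p+sh^{1-n})$ balls of radius $h$. Outside it, $\Phi_0(\pi(x))$ has mass at most
$$\mathbf M(\phi_0(x))+\mathbf M(\phi_0(\iota x))\le2\omega_p(\Omega)+4\varepsilon.$$
Theorem 4.3 now gives a $(2p-2s)$-sweepout of $\Omega_2$. Let $\varepsilon\to0$. ∎

**Corollary 6.4.** *For all $p\ge2$,*
$$0\le a_{n,k}-p^{-m/n}\omega_p(\Omega)\le C\big(p^{-1/n}(\log p)^{m-1}\big)^{k/(n-1)}.$$

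*Proof.* Put $b_p=p^{-m/n}\omega_p(\Omega)$. By (1.2), $b_p\le b_{\ell^np}\to a_{n,k}$ as $\ell\to\infty$. This is the first inequality.

For the second, we may assume $p$ is large. Apply Proposition 6.3 with $h=(s/p)^{1/(n-1)}$ and divide by $2p^{m/n}$:
$$(1-s/p)^{m/n}\,b_{2p-2s}\le b_p+C(sp^{-1/n})^{k/(n-1)}.$$
The sequence $b_p$ is bounded, and $s/p\le(sp^{-1/n})^{k/(n-1)}$ for large $p$. Therefore
$$b_{2p-2s(p)}\le b_p+C\big(s(p)\,p^{-1/n}\big)^{k/(n-1)}.$$

Iterate this, with $p_0=p$ and $p_{i+1}=2p_i-2s(p_i)$. We have $(3/2)^ip\le p_i\le2^ip$ and $s(p_i)\le C(1+i)^{m-1}s(p)$. So the sum of the errors is at most a constant times the first one. Since $b_{p_i}\to a_{n,k}$, the result follows. ∎

## 7. Proof of the main theorems

We compare $M$ with $\Omega$ by cutting both into cubes. Call a domain *flat* if its ambient manifold $N$ is flat. All the domains in Theorem 1.2 are flat.

**Lemma 7.1.** *Let $M$ be a domain and let $0<h\le r\le r_0$. There are finitely many Euclidean cubes $Q_i$, with sides $\ell_i\in\{h,2h,4h,\dots\}$, and smooth embeddings $f_i:Q_i\to M$ whose images have disjoint interiors, such that:*

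1. *each $f_i$ distorts lengths by a factor of at most $1+Cr^2$, and preserves lengths if $M$ is flat;*
2. *$\sum_i\ell_i^{n-1}\le Cr^{-1}\log(2r/h)$;*
3. *$\operatorname{cov}\big(M\setminus\bigcup_if_i(Q_i),h\big)\le Cr^{-1}h^{1-n}$.*

*Proof.* Take a maximal $r$-separated set $y_1,y_2,\dots$ in $M$. It has at most $Cr^{-n}$ points. Put
$$U_a=\big(\operatorname{int}M\cap B(y_a,r)\big)\setminus\bigcup_{b<a}\bar B(y_b,r),\qquad\Gamma=\partial M\cup\bigcup_a\partial B(y_a,r).$$
The $U_a$ are disjoint open sets. They cover $M\setminus\Gamma$, and their boundaries lie in $\Gamma$. For $\ell\le2r$ we have $\operatorname{cov}(\Gamma,\ell)\le Cr^{-1}\ell^{1-n}$.

In normal coordinates at $y_a$, take nested grids of meshes $h,2h,4h,\dots$. Select the maximal closed grid cubes contained in $U_a$. Property 1 is the usual estimate for normal coordinates.

By maximality, a selected cube of side $\ell$ lies in $\Gamma^{C\ell}$, which has volume at most $C\ell/r$. So the cubes of each size contribute at most $C/r$ to the sum in property 2. There are at most $C\log(2r/h)$ sizes.

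Finally, the uncovered set lies in $\Gamma^{Ch}$, which gives property 3. ∎

**Proposition 7.2.** *Let $M,M'$ be domains of volume 1, and let $0<h\le r\le r_0$. Put $\varepsilon=r^2+h/r$, or $\varepsilon=h/r$ if both domains are flat. If $\varepsilon\le c$, then*
$$\omega_p(M')\le(1+C\varepsilon)\,\omega_p(M)+C\big(p+r^{-1}h^{1-n}\log(2r/h)\big)h^k.$$

*Proof.* By properties 1 and 3, the cubes in Lemma 7.1 have total volume $1+O(\varepsilon)$.

Apply the lemma to $M'$, obtaining a collection $\mathcal Q'$. Apply it to $M$ with $h/(1+K\varepsilon)$ in place of $h$, and dilate the resulting cubes by $1+K\varepsilon$, obtaining a collection $\mathcal Q$. All sides now lie in $\{h,2h,\dots\}$. For a suitable constant $K$, the total volume of $\mathcal Q$ is at least that of $\mathcal Q'$.

Match the two collections, working from the largest side down. At side $\ell$, pair off as many cubes as possible. The unpaired cubes all belong to one collection. If $\ell>h$, cut each of them into $2^n$ cubes and carry these to the next size.

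At each size, one of the two collections receives no carried cubes. So the number of pairs of side $\ell$ is at most the number of original cubes of side $\ell$ in $\mathcal Q$ and $\mathcal Q'$ together. Hence the paired cubes still satisfy property 2. By the volume inequality, all of $\mathcal Q'$ is used.

Apply Proposition 5.1 to the paired cubes. We have $\Lambda\le1+C\varepsilon$. The set $E$ consists of the uncovered part of $M'$ and the boundaries of the paired cubes. By properties 2 and 3, $\operatorname{cov}(E,h)\le Cr^{-1}h^{1-n}\log(2r/h)$. ∎

*Proof of Theorems 1.1 and 1.2(a).* By scaling, assume $\operatorname{Vol}(M)=1$. Let $p$ be large and put $\epsilon_p=p^{-1/n}\log p$. For $\epsilon_p\le r\le r_0$, choose
$$h=\Big(\frac{\log p}{rp}\Big)^{1/(n-1)}=p^{-1/n}(\epsilon_p/r)^{1/(n-1)}.$$
Then $h/r\le\epsilon_p/r\le(\epsilon_p/r)^{k/(n-1)}$ and $\log(2r/h)\le C\log p$. Therefore
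$$\big(p+r^{-1}h^{1-n}\log(2r/h)\big)h^k\le Cph^k=Cp^{m/n}(\epsilon_p/r)^{k/(n-1)}.$$

Apply Proposition 7.2 to the pairs $(\Omega,M)$ and $(M,\Omega)$, and use $\omega_p(\Omega)\le a_{n,k}p^{m/n}$. Whenever the right side below is small, we get
$$p^{-m/n}\,|\omega_p(M)-\omega_p(\Omega)|\le C\big(r^2+(\epsilon_p/r)^{k/(n-1)}\big).\tag{7.1}$$
The term $r^2$ is absent if $M$ is flat.

In general, take $r=\epsilon_p^{\,k/(2n+k-2)}$. Both terms in (7.1) then equal $\epsilon_p^{\,2k/(2n+k-2)}$. The error in Corollary 6.4 is of smaller order, because $\frac{k}{n-1}>\frac{2k}{2n+k-2}$. This proves Theorem 1.1.

If $M$ is flat, take $r=r_0$. By (7.1) and Corollary 6.4, the relative error is $O\big(p^{-k/(n(n-1))}(\log p)^\gamma\big)$. Since $\frac mn-\frac{k}{n(n-1)}=\frac{n-k-1}{n-1}$, this proves Theorem 1.2(a). ∎

*Proof of Theorem 1.2(b).* Here $k=n-1$ and $m=1$. Assume $\operatorname{Vol}(M)=1$. Corollary 6.4 gives $\omega_p(\Omega)=a_{n,n-1}p^{1/n}+O(1)$.

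Any two parallelepipeds of equal volume can be cut into finitely many pairwise congruent convex polytopes [Ha]. A flat torus has a parallelepiped as a fundamental domain, and after further subdivision the pieces embed in the torus.

So Proposition 5.1 applies between $M$ and $\Omega$ in both directions, with $\Lambda=1$ and $\operatorname{cov}(E,h)\le Ch^{1-n}$. Letting $h\to0$ gives $|\omega_p(M)-\omega_p(\Omega)|\le C$. ∎
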